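\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Topology of Minimal Submanifolds]
{Topology and Optimal Curvature Bounds of\\ Minimal Submanifolds in the Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension and codimension, which isotopy classes contain a complete properly embedded minimal submanifold of the hyperbolic space. The maximum principle is the only obstruction, and the submanifold can be chosen area-minimizing. The infimum of $\sup|A|^2$ over the minimal $n$-dimensional submanifolds in a class equals $nk/(n-k)$, where $k$ is the largest handle index that the class requires. In particular, every open $n$-manifold is diffeomorphic to a complete area-minimizing submanifold of $\HH^{2n}$.
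\end{abstract}

\maketitle

\section{Introduction}\label{sec-Intro}

By the work of Anderson \cite{A1}, \cite{A2}, every closed submanifold $\Gamma$ of the sphere at infinity bounds a complete area-minimizing variety in the hyperbolic space. Regularity at infinity was established by Hardt and Lin \cite{HL} for hypersurfaces and by Lin \cite{L2} in higher codimension. See \cite{HJ}, \cite{JX} for boundary expansions and \cite{W} for more general ambient spaces.

The best understood examples are the graphs of solutions of
\begin{align}\label{eq-main}
\begin{split}
\Delta f-\frac{f_if_j}{1+|\nabla f|^2}f_{ij}+\frac nf=0,\quad f&>0\quad\text{in }\Omega\subset\R^n,\\
f&=0\quad\text{on }\partial\Omega.
\end{split}
\end{align}
Lin \cite{L1} solved \eqref{eq-main} in bounded mean convex $C^2$-domains. Han, Shen and Wang \cite{HSW} found the optimal H\"older estimate for $f$. From it they deduced that \eqref{eq-main} has a unique solution $f\in C(\bar\Omega)\cap C^\infty(\Omega)$ in every bounded convex domain, however singular, and that this solution is concave \cite[Theorem 3.1]{HSW}.

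Regularity at infinity shows that a smooth minimizer with a smooth asymptotic boundary has finite topology. It does not say which topologies occur. For surfaces in $\HH^3$, this question was studied by de Oliveira and Soret \cite{OS}, and Mart\'in and White \cite{MW} proved that every open orientable surface has a proper area-minimizing embedding. See also \cite{C}. In this paper we answer the question in all dimensions and codimensions. We prescribe the embedding as well as the manifold, and we find the least curvature that each embedding requires.

Throughout, $2\le n<N$. Let $M\subset\R^N$ be a nonempty, smooth, properly embedded $n$-dimensional submanifold without boundary, possibly of infinite topological type. A \emph{realization} of $M$ is its image under a diffeomorphism $\R^N\to\HH^N$. Realizations are properly embedded, hence complete. Let $k(M)\in\{0,\dots,n\}$ be the least $k$ such that, after a diffeomorphism of $\R^N$, the origin is not on $M$ and the distance to the origin is a Morse function on $M$ with all indices at most $k$. We write $A$ for the second fundamental form in $\HH^N$.

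\begin{theorem}\label{thrm-main}
Let $M\subset\R^N$ be as above and $k=k(M)$. Then $M$ has a minimal realization if and only if $k\le n-1$. In this case, for any $\eta>0$, it has a realization which is area-minimizing mod $2$ and satisfies
\begin{equation}\label{eq-bound}
|A|^2<\frac{nk}{n-k}+\eta\quad\text{everywhere}.
\end{equation}
If $1\le k\le n-1$, every minimal realization has a point where $|A|^2>\frac{nk}{n-k}$.
\end{theorem}

Thus the constant in \eqref{eq-bound} is optimal for each individual $M$. For example, every open orientable surface has a proper area-minimizing embedding in $\HH^3$ with principal curvatures less than $1+\eta$, while principal curvatures at most $1$ force a disk; compare \cite{U}, \cite{Ep}. An oriented submanifold which minimizes mod $2$ also minimizes among integral currents.

For finite topology, the asymptotic boundary can be chosen smooth, and it forces the topology of the minimizer. In codimension at least three there is no restriction on the embedding.

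\begin{theorem}\label{thrm-compact}
Let $M$ be a compact $n$-dimensional submanifold of a closed ball $\bar B\subset\R^N$, meeting $\partial B$ transversally in $\partial M$.

{\rm(1)} Suppose that the distance to the center is a Morse function on $M$ with indices at most $k\le n-1$, and let $\eta>0$. Then there is a smooth closed submanifold $\Gamma\subset\partial_\infty\HH^N$ such that every mod $2$ minimizer $\Sigma$ spanning $\Gamma$ is smooth, satisfies \eqref{eq-bound}, and has $(\overline{\HH^N},\bar\Sigma)$ $C^1$-diffeomorphic to $(\bar B,M)$.

{\rm(2)} If $N-n\ge3$ and $M$ has no closed component, then the hypothesis of {\rm(1)} holds with $k=n-1$ after an isotopy.
\end{theorem}

Spanning is defined in Section \ref{sec-infinity}, where we also recall why such minimizers exist. For $n=2$ and $N=4$, Theorem \ref{thrm-compact} shows that every ribbon knot, suitably placed in $\partial_\infty\HH^4$, bounds a complete embedded area-minimizing disk. The relation between ribbon disks and minimal disks in the Euclidean ball is due to Hass \cite{Ha}.

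For abstract manifolds we obtain the following result.

\begin{theorem}\label{thrm-abstract}
{\rm(1)} Every $n$-manifold without boundary and without compact components is diffeomorphic to a complete properly embedded submanifold of $\HH^{2n}$ which is area-minimizing mod $2$. If $n$ is a power of $2$, the dimension $2n$ cannot be lowered.

{\rm(2)} Every open subset of $\R^n$ is diffeomorphic to a complete properly embedded area-minimizing hypersurface of $\HH^{n+1}$.
\end{theorem}

Hence the Whitehead manifold is an area-minimizing hypersurface of $\HH^4$ and, by \cite{DF}, uncountably many exotic $\R^4$'s are area-minimizing hypersurfaces of $\HH^5$. When infinitely many handles are needed, we make no claim about the regularity of the asymptotic boundary.

The necessary conditions in Theorem \ref{thrm-main} come from the classical index count for distance functions, as in \cite{AF}. The work lies in the converse. We perform surgeries on $\Gamma$ at smaller and smaller scales and show that each adds exactly one handle to the minimizer. For $1$-handles of surfaces in $\HH^3$, this is the bridge principle at infinity of \cite{MW}, and we follow the inductive scheme of that paper. Thin handles were used for similar purposes in \cite{LM} and \cite{El}. Our handles open so slowly that every blow-up limit is the solution over a \emph{convex} cone or cylinder. The theorem of Han, Shen and Wang then gives uniqueness and smoothness of these limits in all dimensions, and the Codazzi equations give the constant $nk/(n-k)$.

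Section \ref{sec-infinity} collects the facts we need about minimizers near infinity. Section \ref{sec-convex} treats the convex models, and Section \ref{sec-handle} attaches one handle. Theorems \ref{thrm-main} and \ref{thrm-compact} are proved in Section \ref{sec-realization}, and Theorem \ref{thrm-abstract} in Section \ref{sec-open}.

\section{Minimizers near Infinity}\label{sec-infinity}

We regard $\HH^N$ as the unit ball with boundary $S$, and write $(\omega,t)$ for the point $(1-t)\omega$, where $\omega\in S$ and $0\le t\le1$. Let $\cX$ be the set of locally rectifiable $n$-cycles mod $2$ in $\HH^N$ which minimize mass under compactly supported changes. We give $\cX$ the metrizable topology of local flat convergence together with weak convergence of the mass measures $\|T\|$. Set
$$\partial_\infty T=\overline{\spt T}\cap S,\qquad \Lambda(T)=\sup_p\|T\|(B_1(p)),$$
where $B_1(p)$ is a hyperbolic unit ball. We use four standard facts; see \cite[4.2.26]{F}, \cite{DHMS}, \cite{Al} and \cite{A1}.

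{\it Compactness.} A sequence in $\cX$ with locally bounded mass has a subsequence converging in $\cX$, and the supports converge locally. Where the limit is a smooth submanifold, it has multiplicity one, and the convergence is smooth by Allard's theorem.

{\it Constancy.} If $T\ne0$ is supported in a connected properly embedded submanifold of dimension at most $n$, then the dimension is $n$ and $T$ is that submanifold.

{\it Convex hulls.} The support of $T$ lies in the convex hull of $\partial_\infty T$. Hence
\begin{equation}\label{eq-hull}
\operatorname{dist}(\omega,\partial_\infty T)\le Ct\quad\text{for }(\omega,t)\in\spt T.
\end{equation}
If $T_i\to T$, then $\partial_\infty T$ lies in the upper limit of the sets $\partial_\infty T_i$. If $\partial_\infty T$ has at most one point, then $T=0$.

{\it Intersection numbers.} Let $P\subset\overline{\HH^N}$ be an $(N-n)$-disk with $P\cap S=\partial P$ disjoint from $\partial_\infty T$. The mod $2$ intersection number $T\cdot P$ is invariant under homotopies through such disks. It passes to the limit if the sets $\partial_\infty T_i$ stay away from $\partial P$.

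Suppose $p_i=(\omega_i,t_i)\to q\in S$. To \emph{blow up at $p_i$}, we take a half-space model in which $q$ is finite and move $p_i$ to $(0,1)$ by a horizontal translation and a dilation. These are isometries. Smooth coordinates on $S$, centered at $\omega_i$ and divided by $t_i$, then converge to linear coordinates on $\R^{N-1}$, and $t/t_i$ converges to the height.

Let $L\subset S$ be a submanifold and $I$ an interval. A \emph{section over $L\times I$} is a set $\{(\exp_qv(q,t),t):q\in L,\ t\in I\}$, where $v$ is a $C^1$ normal field with values in a thin tubular neighborhood of $L$. We denote by $N_q$ the fiber of this neighborhood at $q$, and put $P_q=(N_q\times\{t\})\cup(\partial N_q\times[0,t])$. The next lemma is a version of the $C^1$-regularity in \cite{HL}, \cite{L2}.

\begin{lemma}\label{lemma-infinity}
Let $U\subset S$ be open, let $L$ be a smooth submanifold of dimension $d\le n-1$ which is closed in $U$, and let $K\subset L$ be compact. For any $\Lambda,\eta>0$, there is a $\tau>0$ with the following property. Let $T\in\cX$ satisfy $\Lambda(T)\le\Lambda$ and $\partial_\infty T\cap U\subset L$, and let $q\in K$ and $0<t\le\tau$. Then $N_q\times\{t\}$ contains at most one point of $\spt T$. It contains one if and only if $d=n-1$ and $T\cdot P_q=1$. Near such a point, $T$ is a smooth section with $|v|\le\eta t$ and $|Dv|\le\eta$.
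\end{lemma}

\begin{proof}
Take such $T_i,q_i,t_i$ with $t_i\to0$, and $p_i\in\spt T_i\cap(N_{q_i}\times\{t_i\})$. Blow up at $p_i$. A subsequence converges to a nonzero cycle supported in the vertical half-space over an affine $d$-plane, the limit of $L$. By constancy, $d=n-1$ and the limit is this half-space. So the convergence is smooth, which gives the estimates for $v$.

By \eqref{eq-hull}, all points of $\spt T_i\cap P_{q_i}$ lie at bounded hyperbolic distance from $p_i$. In the limit, $N_{q_i}\times\{t_i\}$ meets the half-space once and transversally. Hence, for large $i$, $p_i$ is the only intersection point and $T_i\cdot P_{q_i}=1$. Conversely, if $T\cdot P_q=1$, then $\spt T$ meets $P_q$. For small $t$, it does so in $N_q\times\{t\}$ by \eqref{eq-hull}.
\end{proof}

In particular, $L$ is disjoint from $\partial_\infty T$ if $d<n-1$, or if $d=n-1$ and all $T\cdot P_q$ vanish.

Let $\Gamma\subset S$ be a smooth closed $(n-1)$-dimensional submanifold. We say that $T\in\cX$ \emph{spans} $\Gamma$, and write $T\in\cM(\Gamma)$, if for some $\tau>0$ the set $\overline{\spt T}\cap\{t\le\tau\}$ is a section over $\Gamma\times[0,\tau]$ with $v(\cdot,0)=0$. In this case $T\cdot P$ is the mod $2$ linking number of $\Gamma$ and $\partial P$. Note that $\cM(\emptyset)=\{0\}$. With Euclidean balls and measure, set
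$$\Theta(\Gamma)=\sup_{q,s}s^{1-n}\mathcal H^{n-1}(\Gamma\cap B_s(q)).$$

\begin{lemma}\label{lemma-mass}
The set $\cM(\Gamma)$ is nonempty and compact, and $\Lambda(T)\le C(N)\Theta(\Gamma)$ for all $T\in\cM(\Gamma)$.
\end{lemma}

\begin{proof}
Fix $p$ and let $r$ be the hyperbolic distance to $p$. Set
$$g(r)=\sinh^{1-n}r\int_0^{\min(r,1)}\sinh^{n-1}s\,ds.$$
Then $g\coth r\ge g'$. Hence the divergence of $g\,\partial_r$ along any $n$-plane is at least $g'+(n-1)g\coth r$, which is the characteristic function of $B_1(p)$.

Let $T'$ be a compact minimizer whose boundary is a $C^1$-submanifold outside $B_1(p)$. Its first variation along a field $X$ is at most $\int_{\partial T'}|X|$. To see this, flow $T'$ along $-X$ and add the strip swept out by its boundary. Therefore,
$$\|T'\|(B_1(p))\le C\int_{\partial T'}\sinh^{1-n}r.$$
If $\partial T'$ lies at height $t\to0$ and converges to $\Gamma$ in $C^1$, the right side has upper limit at most
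$$C\int_\Gamma\Big(\frac{1-|p|^2}{|p-\omega|^2}\Big)^{n-1}d\mathcal H^{n-1}(\omega)\le C\Theta(\Gamma),$$
where we summed over dyadic annuli. Applied to the parts $\{t\ge\tau\}$ of $T\in\cM(\Gamma)$, this bounds $\Lambda(T)$.

Applied to minimizers with boundary $\Gamma\times\{\tau\}$, it yields a limit $T\in\cX$ as $\tau\to0$ with $\Lambda(T)<\infty$. These minimizers lie in the convex hulls of their boundaries, so $\partial_\infty T\subset\Gamma$ and $T\cdot P_q=1$ for $q\in\Gamma$. By Lemma \ref{lemma-infinity}, $T\in\cM(\Gamma)$. The same reasoning applies to limits of elements of $\cM(\Gamma)$.
\end{proof}

By the two lemmas, the sections describing the elements of $\cM(\Gamma)$ exist on a common collar, and $|v|/t+|Dv|\to0$ uniformly as $t\to0$.

\section{Convex Cones and Cylinders}\label{sec-convex}

In this section we use the half-space model, with $t$ as the height. Let $0\le k\le n-1$ and $l=n-k$. We consider the totally geodesic subspace
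$$\HH^{n+1}=\{(x,y,t):x\in\R^k,\ y\in\R^l,\ t>0\}\subset\HH^N.$$
A \emph{model domain} in $\R^k\times\R^l$ is either the cylinder $\{|y|<1\}$ or, if $k\ge1$, a cone $\{x_1+m|y|<0\}$ with $m\ge0$. We call $L=\R^k\times\{0\}$ the axis.

\begin{lemma}\label{lemma-model}
For each model domain $\Omega$, there is a connected properly embedded minimal hypersurface $\Sigma_\Omega\subset\HH^{n+1}$ with the following properties.

{\rm(1)} Let $T\in\cX$ be nonzero, with $\Lambda(T)<\infty$ and $\partial_\infty T\subset\partial\Omega\cup\{\infty\}$. If $\Omega$ is the cylinder and $k=n-1$, assume also that $T\cdot P=0$ for all $(N-n)$-dimensional hemispheres $P$ of radius greater than $1$ centered on $L$ and orthogonal to $L$. Then $T=\Sigma_\Omega$.

{\rm(2)} Let $\gamma>0$ and $e\in\R^k$, with $e_1>0$ if $\Omega$ is a cone. Then the field $e\cdot\partial_x+\gamma(y\cdot\partial_y+t\partial_t)$ is nowhere tangent to $\Sigma_\Omega$.
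\end{lemma}

\begin{proof}
By the convex hull property, $T$ is supported in $\HH^{n+1}$. We use the maximum principle of Solomon and White \cite{SW}: if the support of a stationary $n$-varifold touches a connected minimal hypersurface from one side, then it contains the hypersurface.

{\it Step 1.} Let $\Omega'$ be a bounded convex domain containing the origin, and let $\Sigma'$ be the graph of the concave solution of \eqref{eq-main} in $\Omega'$. The dilates $\lambda\Sigma'$, $\lambda>0$, foliate $\HH^{n+1}$. On the support of a stationary varifold with asymptotic boundary in $\partial\Omega'$, the function $\lambda$ tends to $1$ at infinity. If it is not identically $1$, it attains an extremum $\lambda_0\ne1$. The support then contains $\lambda_0\Sigma'$, which has the wrong asymptotic boundary. So the support lies in $\Sigma'$.

{\it Step 2.} Let $\Omega$ be a cone. It is the intersection of the half-spaces $\{x_1+my\cdot\theta<0\}$, $|\theta|=1$. The inversion centered at the point $x=(1,0,\dots,0)$, $y=0$ maps them to balls, and so maps $\Omega$ to a bounded convex domain. Let $\Sigma_\Omega$ be the preimage of the graph over that domain. Step 1 and constancy give (1). Step 1 also shows that $\Sigma_\Omega$ is invariant under all isometries preserving $\Omega$.

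Let $\nu$ be the Euclidean unit normal of $\Sigma_\Omega$ pointing away from $\Omega$. For $0<s<1$, the translate of $\Omega$ by $s\partial_{x_1}$ contains $\Omega$, and its image under the same inversion is bounded and convex. Solutions of \eqref{eq-main} increase with the domain. Hence $\nu\cdot\partial_{x_1}\ge0$. The corresponding Jacobi field does not vanish identically, since $\Omega$ is not invariant under these translations. So $\nu\cdot\partial_{x_1}>0$ by the strong maximum principle. The dilation field and $\partial_{x_2},\dots,\partial_{x_k}$ are tangent to $\Sigma_\Omega$, and $x_1\le0$ on $\Sigma_\Omega$ by the convex hull property. Thus
$$\nu\cdot(y\cdot\partial_y+t\partial_t)=-x_1\,\nu\cdot\partial_{x_1}\ge0,$$
and (2) follows.

{\it Step 3.} Let $\Omega$ be the cylinder. In the slab $\{|y\cdot\theta|<1\}$, the problem \eqref{eq-main} has a bounded solution $g(y\cdot\theta)$, given by $g^n\sqrt{1+g'^2}=\text{const}$. The concave solutions in $\{|x|<R,\ |y|<1\}$ increase with $R$ and lie below all these slab solutions. By interior estimates, they converge to a bounded concave solution $f$ in $\Omega$. It is independent of $x$, by concavity, and radial in $y$. Let $\Sigma_\Omega$ be its graph. Concavity gives $f-y\cdot\nabla f\ge f(0)>0$, which is (2).

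We claim that $t$ is bounded on $\spt T$. Otherwise, move points of $\spt T$ with $t\to\infty$ to $(0,1)$ by translations and dilations. The limit is nonzero and supported in the vertical half-space over $L$. As in Lemma \ref{lemma-infinity}, $k=n-1$ and $T$ meets some large hemisphere $P$ exactly once and transversally. This contradicts the assumption.

The dilates $\lambda\Sigma_\Omega$ foliate $\HH^{n+1}$, and $\lambda$ is independent of $x$. On the convex hull of $\partial\Omega\cup\{\infty\}$, we have $1-t\le|y|\le1$. Hence $\lambda$ is bounded above and away from zero on $\spt T$, and tends to $1$ uniformly as $t\to0$. If its supremum or infimum is $\lambda_0\neq1$, then a limit of translates of $T$ along $L$ touches $\lambda_0\Sigma_\Omega$ from one side, and so contains it. But $\lambda_0\Sigma_\Omega$ does not lie in the convex hull. Therefore $\spt T\subset\Sigma_\Omega$, and (1) follows.
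\end{proof}

The next estimate is the source of the optimal constant.

\begin{lemma}\label{lemma-curvature}
For each model domain, $|A|^2\le\dfrac{nk}{n-k}$ on $\Sigma_\Omega$.
\end{lemma}

\begin{proof}
If $k=0$, then $\Sigma_\Omega$ is a hemisphere and $A=0$. Let $k\ge1$. Then $\Sigma_\Omega$ is invariant under $G\times O(l)$. For the cylinder, $G$ is the group of Euclidean motions of $x$, and we set $w=1/t$. For a cone, $G$ is the isometry group of $\HH^k=\{x_1=0,\ y=0\}$, extended so as to preserve $x_1/t$ and $y/t$, and we set $w=\cosh\operatorname{dist}(\cdot,\HH^k)$. In both cases let $u=|y|/t$.

The hypersurface $\Sigma_\Omega$ meets $\{y=0\}$, and does so orthogonally by symmetry. Take a geodesic of $\Sigma_\Omega$ starting there in a $y$-direction, with arclength $s\ge0$. It is normal to the orbits and meets all of them. Along it, the induced metric is $ds^2+w^2g_1+u^2g_2$, where $g_1$ is flat or hyperbolic of dimension $k$ and $g_2$ is the round metric of dimension $l-1$.

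The functions $w$ and $u$ are convex in $\HH^{n+1}$, hence subharmonic on $\Sigma_\Omega$. So $w^ku^{l-1}w'$ and $w^ku^{l-1}u'$ are nondecreasing as long as $u>0$. Since $w'(0)=0$ and $u'(0)>0$, we obtain $u>0$ and $w',u'\ge0$ for all $s>0$.

By symmetry, the principal curvatures are $a$, $b$ and $c$, with multiplicities $k$, $l-1$ and $1$, in the directions of $g_1$, $g_2$ and $\partial_s$. They satisfy $ka+(l-1)b+c=0$ and the Codazzi equations
$$a'=(c-a)\frac{w'}w,\qquad b'=(c-b)\frac{u'}u.$$
Terms involving $b$ are omitted if $l=1$. Hence
\begin{align*}
\tfrac12(|A|^2)'&=k(a-c)a'+(l-1)(b-c)b'\\
&=-k(a-c)^2\frac{w'}w-(l-1)(b-c)^2\frac{u'}u\le0.
\end{align*}
At $s=0$, symmetry gives $b=c=-ka/l$. The orbits of $G$ are umbilic in $\HH^{n+1}$ with curvature $|\nabla\log w|\le1$, so $|a|\le1$. Therefore $|A|^2\le k+k^2/l=nk/l$.
\end{proof}

\section{Handles at Infinity}\label{sec-handle}

We return to the ball model. Let $\Gamma\subset S$ be a smooth closed $(n-1)$-dimensional submanifold, possibly empty. Let $0\le k\le n-1$ and $l=n-k$. A \emph{handle chart of index $k$} is an embedding into $S$ of
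$$\mathcal C=\{|x|\le2,\ |y|\le2,\ |z|\le2\}\subset\R^k\times\R^l\times\R^{N-n-1}$$
in which $\Gamma$ is given by $\{|x|=1,\ z=0\}$. Its core is $D=\{|x|\le1,\ y=0,\ z=0\}$. The chart is \emph{orthogonal} if, along $D$, the vectors $\partial_{y_i}$ have equal length and are orthogonal to each other and to $D$.

On $\mathcal C\times[0,\tau]$, set $\varrho=(|y|^2+t^2)^{1/2}$. Where $\varrho>0$, define
$$\Pi=\Big(e^{\varrho}x,\frac{(y,t)}\varrho\Big)\in\R^k\times S^l_+,\qquad
V=-x\cdot\partial_x+\frac{y\cdot\partial_y+t\partial_t}{\varrho}.$$
Here $S^l_+$ is a closed hemisphere. The fibers of $\Pi$ are parametrized by $(\varrho,z)$, and the kernel of $d\Pi$ is spanned by $V$ and the $\partial_{z_i}$.

A \emph{trace} is a compact $n$-dimensional $C^1$-submanifold $Y\subset S\times[0,\tau]$, meeting the two ends transversally in $\partial Y$, such that
\begin{itemize}
\item $Y$ agrees with $\Gamma\times[0,\tau]$ outside a compact subset of $\operatorname{int}\mathcal C\times[0,\tau)$;
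\item the part $Y_0$ of $Y$ over $\mathcal C$ is nonempty and lies in $\{\varrho>0\}$;
\item $\Pi|_{Y_0}$ has nonsingular differential and is injective on $Y_0\cap\{t=0\}$.
\end{itemize}
For example, let $h(y,t)\le1$ be smooth, with $h(0,0)<0$ and with $h=1$ near $|y|=2$ and near $t=\tau$. Suppose that $\partial_\varrho h\ge0$, with strict inequality where $h=0$. Then
\begin{equation}\label{eq-trace}
Y_0=\{|x|^2=h(y,t),\ z=0\}
\end{equation}
defines a trace, because $V(|x|^2-h)\le0$, with strict inequality on $Y_0$.

We allow $C^1$-isotopies. Between smooth compact submanifolds they can be approximated by smooth ones, and these extend to ambient isotopies.

\begin{lemma}\label{lemma-trace}
Any two traces for the same chart are related by an isotopy which is fixed near $t=\tau$. It is also fixed at $t=0$ if the traces have the same boundary.
\end{lemma}

\begin{proof}
For $\theta\in S^l_+$, let $\varrho_*(\theta)$ be the radius at which the ray in the direction $\theta$ leaves $\{|y|\le2,\ t\le\tau\}$. Set $Q=\{(\zeta,\theta):|\zeta|\le e^{\varrho_*(\theta)}\}$. The frontier of $Y_0$ in $Y$ is mapped bijectively onto $Q'=\{|\zeta|=e^{\varrho_*(\theta)}\}$. Since $Y_0$ is compact, the number of preimages under $\Pi|_{Y_0}$ is locally constant off $Q'$.

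This number is zero outside $Q$, where all components are unbounded. On the connected set $Q\setminus Q'$, it is positive because $Y_0\ne\emptyset$, and it is at most one by the condition at $t=0$. So $Y_0$ is the graph of a map $(\varrho,z)$ over $Q$. The conditions $0<\varrho\le\varrho_*(\theta)$, $|\zeta|e^{-\varrho}<2$ and $|z|<2$ are convex in $(\varrho,z)$, and two such maps agree near $Q'$. Linear interpolation gives the isotopy.
\end{proof}

Next we put the usual description of a critical level into this form. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$.

\begin{lemma}\label{lemma-Morse}
Let $M\subset\R^N$ be properly embedded and let $r$ be the distance to the origin. Suppose that $r|_M$ has exactly one critical point in $R=\{a\le r\le b\}$, and that it is interior and nondegenerate of index $k\le n-1$. Let $\psi:\{r=a\}\to S$ be a diffeomorphism and $\Gamma=\psi(M\cap\{r=a\})$. Then $\Gamma$ has an orthogonal handle chart of index $k$ such that, for every $\tau$, the map $(\psi,\tau)$ extends to a diffeomorphism $R\to S\times[0,\tau]$ which takes $M\cap R$ to a trace.
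\end{lemma}

\begin{proof}
Let $c$ be the critical value. Away from this level the pair is a product, so we may assume $R=\{|r-c|\le\sigma\}$ with $\sigma$ small. Near the critical point, $M$ is a radial graph over a submanifold of the sphere. By the Morse lemma, there are coordinates on the sphere in which $M$ is $\{r=c-|x|^2+|y|^2,\ z=0\}$.

Fix a small $\kappa$ and take $\sigma\ll\kappa^2$. Outside the part $|y|\le\kappa/2$ of this chart, the level sets of $M\cap R$ are $C^1$-close to each other. A small level-preserving isotopy, fixed on the inner sphere, therefore makes $M\cap R$ a product outside the chart and gives it the equation
$$|x|^2=|y|^2+\sigma-\chi(|y|/\kappa)(r-c+\sigma),\quad z=0$$
inside. Take $x/\sqrt{|y|^2+\sigma}$, $y/\kappa$, $z/\kappa$ as new coordinates, and put $r-c+\sigma=2\sigma\beta(t)$ with $\beta=1-t/\tau$. We obtain a handle chart and the set \eqref{eq-trace} with
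$$h=1-\frac{2\sigma\chi(|y|)\beta(t)}{\sigma+\kappa^2|y|^2}.$$
Deform $\beta$ to vanish near $\tau$, keeping $\beta(0)=1$ and $\beta'<0$ where $\beta>0$. The result is a trace, which we transfer to $S$ by $\psi$.

An isotopy of handle charts carries this trace along and fixes it near $t=\tau$. So it remains to deform the chart into an orthogonal one. We precompose with three maps, each isotopic to the identity through embeddings of the same form.

First, use $(x,\frac12y+(1-|x|^2)p(x),z)$, where $p$ is supported close to $|x|=1$. Its values on $|x|=1$ can be chosen so that $D$ meets $\Gamma$ orthogonally. Second, let $-X_i$ be the orthogonal projection of $\partial_{y_i}$ to $TD$, extended with compact support in $|x|<2$. By the first step, $X_i$ is tangent to $\partial D$. Replace $x$ by its image under the time-one flow of $\sum y_iX_i$. Now $\partial_{y_i}\perp D$. Third, replace $y$ by $B(x)y$, where $B$ is a small multiple of the inverse square root of the Gram matrix of the $\partial_{y_i}$.
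\end{proof}

Fix an orthogonal handle chart. For small $\eps>0$, set $\delta=\eps^{6/\eps}$ and
$$\mu_\eps(s)=\chi(s)\big(\delta s^{-2}+\eps s^{-\eps}\big),\qquad \phi_\eps(s)=\int_s^\infty\mu_\eps,\qquad F=1-|x|^2-\phi_\eps(|y|).$$
Let $\Gamma_\eps$ agree with $\Gamma$ outside $\mathcal C$ and with $\{F=0,\ z=0\}$ in $\mathcal C$. We have
\begin{equation}\label{eq-dF}
dF=-2x\cdot dx+\mu_\eps(|y|)\,d|y|.
\end{equation}
At $t=0$ this gives $VF\ge0$, with strict inequality on $\Gamma_\eps$. Since $\phi_\eps(0+)=\infty$, the set $\Gamma_\eps$ is a smooth closed submanifold which avoids $\{y=0\}$, and $\Pi$ is injective on $\Gamma_\eps\cap\mathcal C$.

As $\eps\to0$, we have $\Gamma_\eps\to\Gamma$ as flat chains mod $2$, and the upper limit of the sets $\Gamma_\eps$ lies in $\Gamma\cup D$. The function $F$ is monotone in each $|x_i|$ and $|y_i|$, so almost every coordinate line in $\{z=0\}$ meets $\Gamma_\eps$ at most twice. Hence $\Theta(\Gamma_\eps)$ is bounded. By Lemma \ref{lemma-mass},
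\begin{equation}\label{eq-uniform}
\Lambda(T)\le C\quad\text{for }T\in\cM(\Gamma_\eps),\text{ with $C$ independent of $\eps$}.
\end{equation}

The term $\delta s^{-2}$ creates the handle, and the term $\eps s^{-\eps}$ makes it open slowly. To be precise, let $\eps_i,s_i\to0$ and $\eps_is_i^{-\eps_i}\to m\in[0,\infty]$. Then, locally uniformly for $\sigma\in(0,\infty)$,
\begin{equation}\label{eq-slow}
\mu_{\eps_i}(s_i\sigma)\to m,\qquad\text{and}\quad\phi_{\eps_i}(s_i\sigma)\to0\ \text{ if }m<\infty.
\end{equation}
Indeed, $\eps_i(s_i\sigma)^{-\eps_i}\to m$. If $m<\infty$, this quantity is eventually less than $1/\eps_i$, which means $s_i\sigma>\delta_i^{1/3}$. Then $\delta_i(s_i\sigma)^{-2}\le\delta_i^{1/3}$ and $\phi_{\eps_i}(s_i\sigma)\le\delta_i^{2/3}+2\eps_i$.

\begin{lemma}\label{lemma-blowup}
For any $\eta>0$, there is a $\tau_*>0$ such that the following holds for $\eps\le\tau_*$ and $T\in\cM(\Gamma_\eps)$. At each point of $\spt T$ with $t\le\tau_*$, the cycle $T$ is smooth and satisfies \eqref{eq-bound}. If the point lies over $\mathcal C$, the differential of $\Pi|_T$ is nonsingular there.
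\end{lemma}

\begin{proof}
Suppose that this fails at points $p_i\in\spt T_i$ of height $t_i\to0$, where $T_i\in\cM(\Gamma_{\eps_i})$ and $\eps_i\to0$. Blow up at $p_i$. By \eqref{eq-uniform}, a subsequence converges to some $T_\infty\in\cX$ with $\Lambda(T_\infty)<\infty$ and $(0,1)\in\spt T_\infty$. By Allard's theorem, it suffices to show that $T_\infty$ is smooth, satisfies $|A|^2\le nk/(n-k)$ and, if the $p_i$ lie over $\mathcal C$, is a hypersurface of $\{z=0\}$ transversal to the limit of $V(p_i)$.

By \eqref{eq-hull}, there are $q_i\in\Gamma_{\eps_i}$ within Euclidean distance $Ct_i$ of $p_i$. If they stay away from $D$, then $\Gamma_{\eps_i}\to\Gamma$ smoothly near them. So $T_\infty$ is the vertical half-space over a tangent plane of $\Gamma$, and we are done since $V(|x|^2)=-2$ on $|x|=1$. We may thus assume $q_i=(x_i,y_i,0)$ with $x_i\to x_\infty$ and $y_i\to0$. Put $s_i=\max(|y_i|,t_i)$ and pass to a subsequence for which \eqref{eq-slow} holds.

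{\it Case 1: $|y_i|/t_i\to\infty$.} If $m<\infty$, then $|x_\infty|=1$ by \eqref{eq-slow}. For any $m$, \eqref{eq-dF} and \eqref{eq-slow} show that $dF/|dF|$ converges, along a subsequence, to a constant covector on bounded sets of the blow-up. This covector is positive on the limit of $V(p_i)$, because $VF=2|x|^2+\mu_{\eps_i}|y|/\varrho$ and $|y|/\varrho\to1$. So $T_\infty$ is a vertical half-space transversal to that limit.

{\it Case 2: $|y_i|\le Ct_i$.} We use the coordinates $(x-x_i,y,z,t)/t_i$ and keep their names. Let $L=\{y=0,\ z=0\}$. By \eqref{eq-dF} and \eqref{eq-slow}, a subsequence of the sets $\{F<0,\ z=0\}$ converges away from $L$, together with the boundaries, to a set $\Omega\subset\{z=0\}$ of one of three kinds:
\begin{itemize}
\item $\{-2x_\infty\cdot x+m|y|<c\}$, where $m<\infty$ and $|x_\infty|=1$;
\item $\{|y|<c\}$, where $m=\infty$ and $c>0$;
\item the empty set or all of $\{z=0\}$.
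\end{itemize}
Thus $\partial_\infty T_\infty\subset\partial\Omega\cup L\cup\{\infty\}$, where $\partial\Omega$ is the boundary within $\{z=0\}$. The sets converge locally in measure, so $\Gamma_{\eps_i}\to\partial\Omega$ locally as flat chains mod $2$. Hence $T_\infty\cdot P$ is the linking number of $\partial P$ and $\partial\Omega$ whenever $\partial P$ avoids $\partial\Omega\cup L\cup\{\infty\}$. Lemma \ref{lemma-infinity}, applied to $L\setminus\partial\Omega$, now gives $\partial_\infty T_\infty\subset\partial\Omega\cup\{\infty\}$. Since $T_\infty\ne0$, the third kind does not occur.

The chart is orthogonal, so $\Omega$ is similar to a model domain. If it is a cylinder with $k=n-1$, a large disk centered on $L$ and orthogonal to $L$ meets $\partial\Omega$ twice. So Lemma \ref{lemma-model}(1) applies, and $T_\infty=\Sigma_\Omega$. The limit of $V(p_i)$ is $-x_\infty\cdot\partial_x$ plus a positive multiple of $y\cdot\partial_y+t\partial_t$. For a cone, the linear function $-x_\infty\cdot x$ increases in the direction $-x_\infty$. Lemma \ref{lemma-model}(2) gives the transversality, and Lemma \ref{lemma-curvature} gives the curvature bound.
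\end{proof}

Suppose that $T\cap\{\tau/2\le t\le2\tau\}$ is a section over $\Gamma\times[\tau/2,2\tau]$. To \emph{straighten} $T$ at $\tau$, we multiply $v$ by a fixed cutoff function of $t/\tau$ which vanishes near $1$ and equals $1$ near $1/2$ and $2$. This is an isotopy of $T$. We can now state the handle attachment theorem.

\begin{theorem}\label{thrm-handle}
Let $\Gamma$ have an orthogonal handle chart of index $k\le n-1$, and let $\eta>0$.

{\rm(1)} Every neighborhood of $\cM(\Gamma)$ in $\cX$ contains $\cM(\Gamma_\eps)$ for small $\eps$.

{\rm(2)} Let $\tau$ be sufficiently small, and then let $\eps$ be sufficiently small. Every $T\in\cM(\Gamma_\eps)$ is smooth and satisfies \eqref{eq-bound} in $\{t\le2\tau\}$, and $T\cap\{\tau/2\le t\le2\tau\}$ is a section over $\Gamma\times[\tau/2,2\tau]$. After straightening at $\tau$, the closure of $T\cap\{t\le\tau\}$ is isotopic to a trace, relative to its boundary.
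\end{theorem}

\begin{proof}
Let $T_i\in\cM(\Gamma_{\eps_i})$ with $\eps_i\to0$. By \eqref{eq-uniform}, a subsequence converges to some $T$ with $\Lambda(T)<\infty$ and $\partial_\infty T\subset\Gamma\cup D$. If $\partial P$ avoids $\Gamma\cup D$, then $T\cdot P$ is the linking number of $\partial P$ and $\Gamma$. Lemma \ref{lemma-infinity}, applied to $D\setminus\partial D$, gives $\partial_\infty T\subset\Gamma$. Each component of $\Gamma$ has points outside $D$, so $T\cdot P_q=1$ along $\Gamma$. The same lemma gives $T\in\cM(\Gamma)$. This proves (1).

For (2), smoothness and \eqref{eq-bound} are in Lemma \ref{lemma-blowup}. Fix a small $\eta'>0$. By (1), Lemma \ref{lemma-infinity} and Allard's theorem, $T\cap\{\tau/2\le t\le2\tau\}$ is a section over $\Gamma\times[\tau/2,2\tau]$ with $|v|\le\eta't$ and $|Dv|\le\eta'$. Let $K$ be the complement in $\Gamma$ of the part $|y|<5/4$ of the chart. Near $K$ we have $\Gamma_\eps=\Gamma$. By \eqref{eq-uniform} and Lemma \ref{lemma-infinity}, $T$ is also a section over $K\times[0,\tau]$, with the same bounds.

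For $t\le\tau$, multiply $v$ by a cutoff function with gradient at most $C/\tau$ which equals $1$ on $\{|y|\le4/3,\ t\le2\tau/3\}$ and vanishes outside $\{|y|<3/2,\ t<3\tau/4\}$. Call the resulting compact submanifold $Y$. Interpolating the sections, we see that $Y$ is isotopic to the straightened $T$ relative to the boundary. By \eqref{eq-hull}, $Y$ satisfies the first condition for a trace.

Where we changed $T$, the submanifold $Y$ is $C\eta'$-close in $C^1$ to $\Gamma\times[0,\tau]$, so $\Pi|_Y$ is nonsingular. Elsewhere it is nonsingular for $t>0$ by Lemma \ref{lemma-blowup}. At $t=0$, $Y$ is tangent to $\Gamma_\eps\times[0,\tau]$, and the remaining conditions follow from \eqref{eq-dF}. Hence $Y$ is a trace.
\end{proof}

\section{Minimal Realizations}\label{sec-realization}

\begin{proof}[Proof of Theorem \ref{thrm-main}]
{\it Step 1.} Let $\Sigma$ be a minimal realization. By Sard's theorem for the normal exponential map, the hyperbolic distance $r$ to a generic point is a Morse function on $\Sigma$. Polar coordinates at that point identify $\HH^N$ with $\R^N$, so some critical point has index at least $k=k(M)$. There,
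$$\nabla^2_\Sigma r=\coth r\;g+\langle A,\partial_r\rangle.$$
Thus the trace-free form $\langle A,\partial_r\rangle$ has $k$ eigenvalues less than $-1$. This is impossible if $k=n$. If $1\le k\le n-1$, the other eigenvalues have sum greater than $k$, and
$$|A|^2>k+\frac{k^2}{n-k}=\frac{nk}{n-k}.$$

{\it Step 2.} Now let $k\le n-1$, and let $r$ be the distance to the origin of $\R^N$. We may assume that $r|_M$ is a Morse function with indices at most $k$ and distinct critical values $c_1<c_2<\cdots$. We first suppose that there are infinitely many. Choose $0<a_0<c_1<a_1<c_2<\cdots$, and set $R_j=\{a_{j-1}\le r\le a_j\}$.

We construct inductively diffeomorphisms $\psi_j:\{r=a_j\}\to S$, numbers $0<\tau_j\le\tau_{j-1}/8$, and open sets $\cU_j\subset\cX$. With $\Gamma_j=\psi_j(M\cap\{r=a_j\})$, we require
$$\cM(\Gamma_j)\subset\cU_j,\qquad\overline{\cU_j}\subset\cU_{j-1}.$$
For $j\ge1$, we also construct a diffeomorphism $\Psi_j:R_j\to S\times[0,\tau_{j-1}]$ with boundary values $\psi_{j-1}$ and $\psi_j$, and we set $Y_j=\Psi_j(M\cap R_j)$. Every $T\in\cU_j$ will have the following properties.
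\begin{itemize}
\item[(a)] In $\{t\ge\tau_j/2\}$, $T$ is smooth, satisfies \eqref{eq-bound}, and has mass less than a constant $C_j$. It is empty there if $j=0$. Its part in $\{\tau_j/2\le t\le2\tau_j\}$ is a section over $\Gamma_j\times[\tau_j/2,2\tau_j]$.
\item[(b)] If $j\ge1$, straighten $T$ at $\tau_{j-1}$ and $\tau_j$, and stretch $[\tau_j,\tau_{j-1}]$ affinely onto $[0,\tau_{j-1}]$. The part of $T$ between these levels is then isotopic to $Y_j$ relative to its boundary.
\end{itemize}

Let $\psi_0$ be the radial projection, so that $\Gamma_0=\emptyset$. Suppose that $\psi_j$ has been constructed. If $j\ge1$, suppose also that $\cM(\Gamma_j)\subset\cU_{j-1}$ and that each element of $\cM(\Gamma_j)$ satisfies Theorem \ref{thrm-handle}(2), with $\tau=\tau_{j-1}$ and with the trace $Y_j$.

Lemma \ref{lemma-Morse}, applied to $R_{j+1}$ and $\psi_j$, gives an orthogonal handle chart for $\Gamma_j$ of index at most $k$. Note that $nk/(n-k)$ increases with $k$. Choose $\tau_j$ small enough for Theorem \ref{thrm-handle}(2), and so that all elements of $\cM(\Gamma_j)$ are sections over $\Gamma_j\times[0,3\tau_j]$. These elements satisfy (a). They satisfy (b) as well, since we can deform the section to zero on $[0,\tau_j]$, and removing a product collar does not change the isotopy class. By Allard's theorem, (a) and (b) persist near the compact set $\cM(\Gamma_j)$. This gives $\cU_j$.

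Next, let $\Gamma_{j+1}=(\Gamma_j)_\eps$, with $\eps$ so small that $\cM(\Gamma_{j+1})\subset\cU_j$ and Theorem \ref{thrm-handle}(2) holds. Since $\cM(\Gamma_{j+1})\ne\emptyset$, there is a trace with boundary $\Gamma_{j+1}$ at $t=0$. Approximate it by a smooth trace $Y_{j+1}$ with the same boundary. By Lemmas \ref{lemma-trace} and \ref{lemma-Morse}, $\psi_j$ extends to a diffeomorphism $\Psi_{j+1}$ taking $M\cap R_{j+1}$ to $Y_{j+1}$. Let $\psi_{j+1}$ be its restriction to the outer sphere. By Lemma \ref{lemma-trace}, the trace $Y_{j+1}$ serves for every element of $\cM(\Gamma_{j+1})$. This completes the induction.

{\it Step 3.} Take $T_j\in\cM(\Gamma_j)$. By (a), the masses are locally bounded, so a subsequence converges to some $\Sigma\in\cX$. It belongs to every $\overline{\cU_j}$, hence to every $\cU_j$. So $\Sigma$ is a smooth properly embedded submanifold, is area-minimizing mod $2$, and satisfies \eqref{eq-bound}.

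Straighten $\Sigma$ at all the levels $\tau_j$. This is done by a diffeomorphism of $\HH^N$ supported in disjoint collars. By (b), there are diffeomorphisms $R_j\to S\times[\tau_j,\tau_{j-1}]$, with boundary values $\psi_{j-1}$ and $\psi_j$, which take $M$ to the straightened $\Sigma$. We map $\{r\le a_0\}$ onto $\{t\ge\tau_0\}$ by a dilation. By the uniqueness of collars for pairs, these maps can be adjusted near the spheres so that they fit together smoothly. Hence $\Sigma$ is a realization of $M$.

If there are only $J$ critical points, we stop at $\Gamma_J$, choose $\tau_J$ so that the elements of $\cM(\Gamma_J)$ are sections over $\Gamma_J\times[0,3\tau_J]$, and let $\Sigma$ be any of them. Both pairs are products beyond the last sphere, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm-compact}]
Part (1) is the last paragraph of the preceding proof, with $\Gamma=\Gamma_J$.

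Part (2) is the usual cancellation of embedded handles in codimension at least three, and we include the argument. Write the embedding as $r\pi$, with $r>0$ and $\pi:M\to S^{N-1}$. We may assume that $r$ is a Morse function with distinct critical values. Fix a Morse--Smale gradient-like field. Consider the graph whose vertices are the interior local maxima and one vertex for $\partial M$, and whose edges are the ascending arcs of the critical points of index $n-1$. It is connected, since $M$ has no closed component.

If there is an interior local maximum, some edge joins two distinct vertices. Let $q$ be its critical point and $p$ its lower vertex. Let $\gamma$ be the compact part of the edge below a level slightly higher than $r(p)$. Morse's cancellation theorem, in the form proved in \cite{La}, states that for any sufficiently small neighborhood $U$ of $\gamma$ there is a function $\tilde r$ which equals $r$ outside a compact subset of $U$ and has no critical points in $U$.

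Since $n+1<N-1$, a small generic perturbation of $\pi$ makes it an immersion along $\gamma$, with $\pi^{-1}(\pi(x))=\{x\}$ for all $x\in\gamma$. By compactness, both properties hold in a neighborhood of $\gamma$, and we take $U$ inside it. The values of $\tilde r$ in $U$ lie between the extreme values of $r$ on $\partial U$. Hence $((1-s)r+s\tilde r)\pi$, $0\le s\le1$, is an isotopy of embeddings in $\bar B$. It removes $p$ and $q$. After finitely many steps, no critical point of index $n$ remains.
\end{proof}

\section{Open Manifolds}\label{sec-open}

An $n$-manifold without boundary and without compact components has a proper Morse function $f\ge1$ with no critical points of index $n$; see \cite{P}. We turn $f$ into the distance function of an embedding.

\begin{proof}[Proof of Theorem \ref{thrm-abstract}]
For (2), regard the open set as a subset $W$ of $S^n$. The radial graph $\{f(\omega)\omega:\omega\in W\}$ is properly embedded in $\R^{n+1}$, and the distance to the origin on it is $f$. Theorem \ref{thrm-main} applies.

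For (1), use $f$ to exhaust the manifold by compact pieces $M_j$, where $M_0=\emptyset$ and each piece arises from the previous one by adding a collar and a handle of index $k\le n-1$. Suppose that $\partial M_j$ is embedded as $\Gamma\subset S^{2n-1}$. If $k=0$, any small coordinate box disjoint from $\Gamma$ is a handle chart. Let $k\ge1$. The normal bundle of $\Gamma$ has rank $n$, so it has a nowhere vanishing section over the attaching sphere $S^{k-1}$. Starting in this direction, extend the sphere to a disk $D$. Since $2k<2n-1$ and $k+(n-1)<2n-1$, a generic such disk is embedded and meets $\Gamma$ only in $\partial D$.

The framing of the attaching sphere is an $(n-k)$-frame in the normal bundle of $D$ along $\partial D$. The Stiefel manifold of $(n-k)$-frames in $\R^{2n-1-k}$ is $(n-2)$-connected, so the frame extends over $D$. A tubular neighborhood of $D$ then gives a handle chart inducing the given framing.

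Take the trace \eqref{eq-trace} with $h=h(\varrho)$. On it, $-t$ has exactly one critical point, at $x=0$, $y=0$. This point is nondegenerate of index $k$, and the trace is $\Gamma\times[0,\tau]$ with the given handle attached. Stacking these traces in successive spherical shells, with $t$ decreasing outward, we obtain a proper embedding in $\R^{2n}$ whose distance function has all indices at most $n-1$. Theorem \ref{thrm-main} applies again.

Finally, let $n$ be a power of $2$ and let $M$ be $\R P^n$ with a point removed. Its normal Stiefel--Whitney class $\bar w_{n-1}$ is nonzero. The top normal class of a properly embedded submanifold of Euclidean space vanishes \cite[Corollary 11.4]{MS}. So $M$ has no proper embedding in $\HH^{2n-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{A1} M. T. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982), 477--494.

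\bibitem{A2} M. T. Anderson, \emph{Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. 58 (1983), 264--290.

\bibitem{AF} A. Andreotti, T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959), 713--717.

\bibitem{C} B. Coskunuzer, \emph{$H$-surfaces with arbitrary topology in hyperbolic $3$-space}, J. Geom. Anal. 27 (2017).

\bibitem{DHMS} C. De Lellis, J. Hirsch, A. Marchese, S. Stuvard, \emph{Regularity of area minimizing currents mod $p$}, Geom. Funct. Anal. 30 (2020), 1224--1336.

\bibitem{DF} S. DeMichelis, M. H. Freedman, \emph{Uncountably many exotic $\R^4$'s in standard $4$-space}, J. Differential Geom. 35 (1992), 219--254.

\bibitem{El} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990), 29--46.

\bibitem{Ep} C. L. Epstein, \emph{The hyperbolic Gauss map and quasiconformal reflections}, J. Reine Angew. Math. 372 (1986), 96--135.

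\bibitem{F} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{HJ} Q. Han, X. Jiang, \emph{Boundary regularity of minimal graphs in the hyperbolic space}, arXiv:1412.7608.

\bibitem{HSW} Q. Han, W. Shen, Y. Wang, \emph{Optimal regularity of minimal graphs in the hyperbolic space}, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1511.01143.

\bibitem{HL} R. Hardt, F.-H. Lin, \emph{Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. 88 (1987), 217--224.

\bibitem{Ha} J. Hass, \emph{The geometry of the slice-ribbon problem}, Math. Proc. Cambridge Philos. Soc. 94 (1983), 101--108.

\bibitem{JX} X. Jiang, J. Xie, \emph{Asymptotics of high-codimensional area-minimizing currents in hyperbolic space}, arXiv:2601.04027.

\bibitem{La} F. Laudenbach, \emph{A proof of Morse's theorem about the cancellation of critical points}, C. R. Math. Acad. Sci. Paris 351 (2013), 483--488.

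\bibitem{LM} H. B. Lawson, M.-L. Michelsohn, \emph{Embedding and surrounding with positive mean curvature}, Invent. Math. 77 (1984), 399--419.

\bibitem{L1} F.-H.Lin, \emph{On the Dirichlet problem for minimal graphs in hyperbolic space}, Invent. Math. 96 (1989), 593--612.

\bibitem{L2} F.-H. Lin, \emph{Asymptotic behavior of area-minimizing currents in hyperbolic space}, Comm. Pure Appl. Math. 42 (1989), 229--242.

\bibitem{MW} F. Mart\'in, B. White, \emph{Properly embedded, area-minimizing surfaces in hyperbolic $3$-space}, J. Differential Geom. 97 (2014), 515--544.

\bibitem{MS} J. Milnor, J. Stasheff, \emph{Characteristic Classes}, Princeton Univ. Press, 1974.

\bibitem{OS} G. de Oliveira, M. Soret, \emph{Complete minimal surfaces in hyperbolic space}, Math. Ann. 311 (1998), 397--419.

\bibitem{P} A. Phillips, \emph{Submersions of open manifolds}, Topology 6 (1967), 171--206.

\bibitem{SW} B. Solomon, B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

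\bibitem{U} K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic $3$-manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 147--168.

\bibitem{W} A. F. Wood, \emph{Convex hulls and area minimizing currents in asymptotically locally hyperbolic manifolds}, arXiv:2608.30700.

\end{thebibliography}

\end{document}
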